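\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\dd{\,\mathrm d}
\newcommand\pr[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand\ang[1]{\langle #1\rangle}
\newcommand\Qf{Q^{\mathrm{far}}}
\newcommand\Qn{Q^{\mathrm{near}}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}

\title{On the Landau--Coulomb Equation under Uniform Shear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the Landau equation with Coulomb
interaction in a uniform shear flow, for every shear rate and without
smallness of the data. The temperature grows like $t^2(\log t)^{4/3}$,
with an explicit constant. After an anisotropic rescaling, the velocity
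distribution tends to a universal law, whose marginal in the flow direction
is the Barenblatt profile of the porous medium equation. The proof rests on
comparing the entropy with that of the Gaussian built on the full
temperature tensor.
\end{abstract}

\maketitle

\section{Introduction}
Uniform shear flow has been a basic example of a gas far from equilibrium
since the work of Truesdell \cite{Tr} and Galkin \cite{Ga}. The shear heats
the gas, and one asks how fast the temperature grows and what shape the
distribution takes. For the Boltzmann equation with Maxwell molecules and
small shear rate, the solutions become self-similar \cite{JNV1,BNV,DL1,Ke}.
For hard potentials, the collisions dominate and the relevant profile is a
Maxwellian, see \cite{DL2}. For soft potentials, the shear dominates and
much less is known. James, Nota and Vel\'azquez \cite{JNV2} analyzed this
regime formally, and Nota and Vel\'azquez \cite{NV} recently studied
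non-Maxwellian asymptotics for it. The soft interaction of most physical
interest is the Coulomb one, described by the Landau equation. The closest
work on it is that of Caja-Lopez, Gualdani and Nota \cite{CGN}, who study
the well-posedness of homoenergetic solutions and predict the long-time
behavior heuristically. We know of no rigorous description of that behavior
for the Landau--Coulomb equation under shear.

We give such a description here. At shear rate $K$, the temperature of every
solution in the class of Definition \ref{def} satisfies
\[
\theta(t)\sim\tfrac1{15}\,t^2\,(3K\log t)^{4/3},
\]
and the rescaled streamwise velocity has the limiting density
$\frac34(1-x^2)_+$. The whole three-dimensional limit is identified in
Theorem \ref{main}.

Like Cai, Fan and Li \cite{CFL}, we work with the full temperature tensor. They repaired the local
hyperbolicity of Grad's 13-moment system by replacing the Maxwellian with
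the Gaussian determined by the temperature tensor, so that the anisotropy is
absorbed in the reference state. We use the tensor twice. First, this Gaussian
bounds the total entropy production by $\log t$ to leading order, whereas
the Maxwellian gives $3\log t$. The constant $1$ is exactly the least
production that the collisions can have, and equality forces the porous
medium equation. Second, we subtract a local temperature tensor from the
distribution, which cancels the leading effect of the Coulomb singularity.
The borrowed tools are Villani's estimate of the collision term by the
entropy production \cite{Vi}, interaction functionals in the spirit of Bony
\cite{Bo}, Cercignani \cite{Ce} and the interaction Morawetz inequality
\cite{CKSTT}, and the blow-up method of Fonseca and M\"uller \cite{FM}.

Section \ref{s2} collects three lemmas from analysis. Section \ref{s3}
introduces the equation and the entropy bound. The modified distribution and
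the a priori estimates are derived in Section \ref{s4}. The limit is
identified in Section \ref{s5}, and Section \ref{s6} closes the paper.

\section{Some preliminary results in analysis}\label{s2}
We write $\ang z=(1+|z|^2)^{1/2}$ and $H(f)=-\int f\log f$. The first lemma
is classical.

\begin{lemma}\label{gauss}
A probability density $f$ on $\R^3$ with covariance $\Theta$ satisfies
$H(f)\le\frac12\log\det(2\pi e\Theta)\le\frac12\sum_i\log(2\pi e\Theta_{ii})$.
\end{lemma}

\begin{lemma}\label{blow}
Let $\lambda$ be a finite measure in $(\sigma,y,x)\in\R^2\times[-\infty,\infty]$.
For almost every $(\sigma_0,y_0)$, the image of $h^{-3}\lambda$ under
\begin{equation}\label{dil}
(\sigma,y,x)\mapsto\big((\sigma-\sigma_0)/h^2,\ (y-y_0)/h,\ (x-y_0)/h\big)
\end{equation}
converges vaguely, as $h\to0$, to
$(m^0\delta_{x=y}+m^+\delta_{x=+\infty}+m^-\delta_{x=-\infty})\dd\sigma\dd y$.
The constants are nonnegative, and their sum is the density at
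$(\sigma_0,y_0)$ of the absolutely continuous part of the
$(\sigma,y)$-marginal of $\lambda$.
\end{lemma}
\begin{proof}
Lebesgue's differentiation theorem for measures holds for rectangles with
sides $h^2$ and $h$, which are the balls of a doubling metric. Apply it to
the marginals of $\lambda$ restricted to $\{x=y\}$, $\{\pm(x-y)>1/n\}$ and
$\{0<|x-y|\le1/n\}$. The density of the last one decreases to zero almost
everywhere as $n\to\infty$.
\end{proof}

\begin{lemma}\label{pme}
Let $\nu(\tau)$, $0\le\tau\le1$, be a weakly continuous family of
probability measures in $(y,w)\in\R^2$ with bounded second moments. Suppose
that its $y$-marginal $\rho$ lies in $L^2((0,1)\times\R)$ and that
\[
\partial_\tau\nu=\Delta_{y,w}(\rho\,\nu),\qquad\nu(0)=\delta_0 .
\]
Then $\rho$ is the Barenblatt solution
$\rho_B=\frac1{12}(3^{4/3}\tau^{-1/3}-y^2/\tau)_+$. Moreover $\nu(1)$ is the
law of $3^{2/3}(X,Z)$, where $X$ has density $\frac34(1-x^2)_+$ and the law
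of $(X,Z)$ is determined by its moments $m_{ij}=\mathbb E X^iZ^j$. These are
given by $m_{00}=1$ and
\begin{equation}\label{mom}
[i(i-1)+4(i+j)]\,m_{ij}=i(i-1)m_{i-2,j}+j(j-1)(m_{i,j-2}-m_{i+2,j-2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $M$ be the distribution function of $\rho$, and let a subscript $\eta$
denote mollification in $y$. Since $\partial_\tau M=\partial_y(\rho^2)$,
\[
\frac{\mathrm d}{\mathrm d\tau}\int M_\eta(1-M_\eta)
=2\int\rho_\eta(\rho^2)_\eta\ge2\int\rho_\eta^3 .
\]
The integral on the left is bounded by the first moment, so $\rho\in L^3$.
We may therefore let $\eta\to0$ in
\[
\|(M-M_B)_\eta(\tau)\|_2^2
=-2\int_0^\tau\!\!\int(\rho-\rho_B)_\eta(\rho^2-\rho_B^2)_\eta ,
\]
which gives $\rho=\rho_B$.

As $\rho\le C\tau^{-1/3}$, testing with functions whose second derivatives
are truncations of $(w^{2j})''$ gives inductively
$\int w^{2j}\dd\nu\le(2j-1)!!\,(C\tau^{2/3})^j$. Thus $\nu$ is determined by
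its moments. On the support of $\nu$, $\rho$ is a polynomial in $y$. Hence
$n_{ij}=\int y^iw^j\dd\nu$ solves $n_{ij}'+i(i-1)n_{ij}/(12\tau)=\dots$,
with a right side involving only $n_{i-2,j}$, $n_{i,j-2}$ and $n_{i+2,j-2}$.
By induction on $j$ and then on $i$, the only solution with the initial
values of $\delta_0$ is $n_{ij}=m_{ij}(9\tau)^{(i+j)/3}$.
\end{proof}

\section{Landau equation and uniform shear flow}\label{s3}
This section fixes the class of solutions and records what the entropy
production controls.

\subsection{Landau equation}
For $v,v_*\in\R^3$ put $z=v-v_*$, $r=|z|$, $\hat z=z/r$, $z_\perp=(z_2,z_3)$
and $\Pi=I-\hat z\otimes\hat z$. Let $F=f(v)f(v_*)$,
$\xi=(\nabla-\nabla_*)\log F$ and $\pr u=\iint uF\dd v\dd v_*$. In a uniform
shear flow of rate $K>0$, the Landau--Coulomb equation reads
\begin{equation}\label{L}
\partial_tf+Kv_2\,\partial_{v_1}f=Q(f):=\nabla\cdot J,\qquad
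J=\int r^{-1}\Pi\xi\,F\dd v_* .
\end{equation}
The entropy production is $D=\pr{\mathfrak d}$, where
$\mathfrak d=|\Pi\xi|^2/(2r)$.

\begin{definition}\label{def}
An \emph{admissible solution} is a family of probability densities
$f\in C([0,\infty);L^1)$ which solves \eqref{L} in distributions, has
$\int(|v|^2f+|\nabla f|^2/f)$ locally bounded in time, and satisfies
$\int_0^tD\le H(f(t))-H(f(0))$ for all $t$.
\end{definition}

\begin{lemma}
Every smooth probability density $f_0$ that is bounded by a Maxwellian and
has finite Fisher information is the initial value of an admissible solution.
\end{lemma}
\begin{proof}
Guillen and Silvestre \cite{GS} proved that for $K=0$, data bounded by a
Maxwellian have a global solution which is smooth, positive, rapidly
decaying and bounded by a Maxwellian at positive times, and whose Fisher
information does not increase. Alternate this flow with the shear flow, in
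time steps $1/n$. A shear step preserves $H$, and multiplies the energy and
the Fisher information by at most $(1+K/n)^2$.

The approximations thus have locally bounded energy, and their square roots
are locally bounded in time with values in $H^1$. They are weakly
equicontinuous in time up to jumps $O(1/n)$. A subsequence converges in
$L^1$, locally uniformly in time. The entropies converge by the $L^3$ and
energy bounds, and $D$ is lower semicontinuous. The weak form of $Q$ pairs
$\sqrt F$, which converges strongly, with $\nabla\sqrt F$, which converges
weakly, through a bounded coefficient. So the limit is admissible.
\end{proof}

Subtracting the mean velocity maps solutions to solutions, so we assume it
is zero. The temperature tensor is $\Theta=\int v\otimes vf$, and
$\theta=\frac13\operatorname{tr}\Theta$. The substitution
$f(t,v)=Kf_1(Kt,K^{1/3}v)$ reduces \eqref{L} to $K=1$, which we assume in
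all lemmas and proofs below.

By Hardy's inequality, $|\cdot|^{-1}*f$ is bounded on bounded time
intervals, and $\int|J|^2/f\le2\||\cdot|^{-1}*f\|_\infty D$. Hence \eqref{L}
is a continuity equation with a square integrable velocity. By the
superposition principle \cite[Theorem 8.2.1]{AGS}, $f(t)$ is the law of an
absolutely continuous random path with $\dot v=v_2e_1-J/f$. Differentiation
along independent copies of this path justifies the chain rules used below.

\subsection{Collision term and entropy production}
We have $\ang{Q,\varphi}=-\frac12\pr{r^{-1}(\nabla\varphi-\nabla\varphi_*)\cdot\Pi\xi}$.
Let $\Qn$ and $\Qf$ be the parts with $r<1$ and $r\ge1$. For either part,
\begin{equation}\label{CS}
|\ang{Q^\bullet,\varphi}|^2\le D\,
\pr{1_\bullet\,|\nabla\varphi-\nabla\varphi_*|^2/r}.
\end{equation}
Set $\kappa=r^{-1}1_{r\ge1}$ and
\[
U=\pr\kappa\le1,\qquad A=\pr{\kappa|\hat z_\perp|^2},\qquad B=\pr{\kappa z_2^2}.
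\]
All derivatives of $F$ in $Q$ are tangential to the spheres $|z|=r$ at fixed
$\bar v=(v+v_*)/2$. We can thus integrate by parts in spite of the cutoff:
\[
\ang{\Qf,\varphi}=\pr{\kappa\,\Pi:\nabla^2\varphi(v)
-2\kappa r^{-2}z\cdot(\nabla\varphi-\nabla\varphi_*)}.
\]
With $\Delta_\perp=\partial_2^2+\partial_3^2$, this gives
\begin{equation}\label{far}
\ang{\Qf,\varphi}=\pr{\kappa\,\Delta_\perp\varphi(v)}
+O\big(\|\nabla\partial_1\varphi\|_\infty U+\|\nabla^2\varphi\|_\infty A\big).
\end{equation}
For $i=1,3$ let $L_i=z_i\partial_{z_2}-z_2\partial_{z_i}$ at fixed $\bar v$.
Then $(L_i\log F)^2\le r^3\mathfrak d/2$, so
\begin{equation}\label{rot}
|\pr{L_iu}|\le\pr{|u|\,(r^3\mathfrak d/2)^{1/2}}.
\end{equation}
Take $u=\omega\hat z_i\hat z_2$ with a bounded weight
$\omega=\omega(\bar v,r)\ge0$. Then $L_iu=\omega(\hat z_i^2-\hat z_2^2)$, and
summing over $i$ yields
\begin{equation}\label{unc}
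\pr\omega\le3\pr{\omega\hat z_2^2}+2\pr{r^3\omega^2\hat z_2^2}^{1/2}D^{1/2}.
\end{equation}

\subsection{Entropy bound from the temperature tensor}
Fix a large time $T$. Put $S=\log T$ and
$Y=1+\sup_{t\le T}(\Theta_{22}+\Theta_{33})$, and write
$\bar D=\int_0^TD\dd t$, and likewise for other functions of time. Constants
in $\lesssim$ and $O(\cdot)$ may depend on the data and on fixed test
functions, but not on $t$ or $T$.

Collisions conserve energy, so
$(\operatorname{tr}\Theta)'=2\Theta_{12}\le2(Y\operatorname{tr}\Theta)^{1/2}$.
Thus $\operatorname{tr}\Theta\lesssim(1+t)^2Y$. Only one diagonal entry of
$\Theta$ carries the factor $t^2$, and Lemma \ref{gauss} gives
\begin{equation}\label{budget}
\bar D\le H(f(T))-H(f(0))\le S+\tfrac32\log Y+C .
\end{equation}

\section{Modified distribution function}\label{s4}
We have no uniform pointwise bound on $f$, so we cannot exclude cold dense
clusters in velocity space, in which collisions are very fast. We remove
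their effect by subtracting their temperature tensor from $f$.

\subsection{Derivation of the modified equation}
Let $\alpha>0$ be a small absolute constant, fixed in Lemma \ref{mor}. Let
$\varepsilon=1/T\le\alpha$ and $k(z,R)=(1+r^2/R^2)^{-\alpha/2}(1+r^2)^{-1}$.
Define $R=R(t,v)$ by
\begin{equation}\label{R}
R=\varepsilon+\alpha\int k(z,R)f_*\dd v_* .
\end{equation}
Since $0\le R\partial_Rk\le\alpha k$, there is a unique solution. It
satisfies $\varepsilon\le R\le2\alpha$ and
$N:=1-\alpha\int\partial_Rk\,f_*\ge1-\alpha$. Implicit differentiation gives
$|\nabla R|\le4\alpha$ and $|\nabla^2R|\lesssim1/R$. In particular
$r+R(v)$, $r+R(v_*)$ and $r+R(\bar v)$ are comparable. Also
$\int_{r\le4R}f_*\lesssim R$.

Unless indicated, $R$ is evaluated at $v$. Define
\begin{gather*}
g=r\min(1,r/R)^2\,1_{r<1}+r^{-2}1_{r\ge1},\qquad G=\varepsilon^2+\pr g,\\
\mathcal E=G+\sqrt{D(G+U)},\qquad
e(v)=\frac\varepsilon R+\int\min\Big(1,\frac rR\Big)
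\Big(\frac kR+\frac1{1+r}\Big)f_*\dd v_* .
\end{gather*}
By \eqref{R} and the comparability just noted,
\begin{equation}\label{e}
\int\frac{r\,f_*}{(r+R)^2}\dd v_*\lesssim e(v)\lesssim1,\qquad
e(v')\lesssim e(v)+\frac{|v-v'|}{R(v)} .
\end{equation}

\begin{lemma}\label{EL}
If $|\nabla^2\chi|\lesssim e$, then $|\ang{\Qn,\chi}|\lesssim\sqrt{D(G+U)}$.
If $|\nabla\chi|\lesssim1$, then $|\ang{\Qf,\chi}|\lesssim\sqrt{DU}$.
\end{lemma}
\begin{proof}
The second claim is immediate from \eqref{CS}. For the first, \eqref{e}
gives $|\nabla\chi-\nabla\chi_*|\lesssim r\min(1,e(v)+r/R)$. The pair
integral in \eqref{CS} is therefore at most a constant times
\[
G+\pr{1_{r\le R}\,r\,e(v)^2}\lesssim G+\int R^2e^3f .
\]
Write $e=\varepsilon/R+e_1+e_2$, where $e_1$ and $e_2$ come from $r\le R$
and $r>R$. We have $R^2(\varepsilon/R)^3\le\varepsilon^2$. H\"older's
inequality gives $R^2e_1^3\lesssim\int_{r\le R}r^3R^{-2}f_*$. Finally
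$R^2e_2^3\lesssim R^2e_2\lesssim\int(g+\kappa)f_*$.
\end{proof}

Choose smooth functions $\eta,n:[0,\infty)\to[0,1]$, with $\eta=1$ on
$[0,1]$ and $\eta=0$ on $[2,\infty)$, and with $n$ nondecreasing, $n(u)=u^2$
near $0$ and $n=1$ on $[2,\infty)$. Let
$\|\varphi\|_*=\sum_{j=2}^4\|\nabla^j\varphi\|_\infty$. We study the
functionals $\pr\Omega$ with kernels
\[
\Omega^\varphi=\frac\alpha{4R}\,\eta(r/R)\,z\cdot\nabla^2\varphi(v)z,
\qquad\Omega^0=\frac{z_1z_2}r\,n(r/R).
\]

\begin{lemma}\label{var}
Let $\|\varphi\|_*\le1$, and let $\chi^\varphi,\chi^0$ be the first
variations of $\pr{\Omega^\varphi},\pr{\Omega^0}$ with respect to $f$. Then
\[
|\nabla\chi^\varphi|+|\nabla\chi^0|\lesssim1,\qquad
|\nabla^2(\chi^\varphi-\varphi)|+|\nabla^2\chi^0|\lesssim e .
\]
\end{lemma}
\begin{proof}
Write $\Omega=\Omega(v,z,R)$ and $R_*=R(v_*)$. By \eqref{R},
\[
\chi(v)=\int\big[\Omega(v,z,R)+\Omega(v_*,-z,R_*)
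+\lambda(v_*)k(z,R_*)\big]f_*\dd v_*,
\]
where $\lambda=\frac\alpha N\int\partial_R\Omega\,f_*$. Both kernels satisfy
$|\partial_R\Omega|\lesssim(r/R)^21_{r\le2R}$, so $|\lambda|\lesssim Re$.
The gradients of all three integrands are bounded.

The Hessian of the third integrand is $O(R_*e(v_*)(r+R_*)^{-2})$. By
\eqref{e}, this is $O(e(v)/R+r/R^2)$ for $r\le R$ and $O(1/r)$ for $r>R$.
Its integral is $O(e)$.

For $\Omega^0$, the first two integrands have Hessians $O(r/(r+R)^2)$, which
again gives $O(e)$. For $\Omega^\varphi$, each of them has Hessian
\[
\frac\alpha{2R}\,\eta(r/R)\nabla^2\varphi(v)+O(rR^{-2}1_{r\le3R}).
\]
Thus $\nabla^2\chi^\varphi=\nabla^2\varphi\,\frac\alpha R\int\eta f_*+O(e)$.
Since $|k-\eta|\lesssim\min(1,r/R)k$, equation \eqref{R} shows that
$\frac\alpha R\int\eta f_*=1+O(e)$.
\end{proof}

The local temperature tensor and the modified distribution are
\[
\vartheta(v)=\frac\alpha{2R}\int\eta(r/R)\,z\otimes z\,f_*\dd v_*,\qquad
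\ang{\tilde f,\varphi}=\int\big(\varphi-\tfrac12\vartheta:\nabla^2\varphi\big)f .
\]
Thus $\ang{\tilde f,\varphi}=\ang{f,\varphi}-\pr{\Omega^\varphi}$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{th}
|\vartheta|\lesssim1,\qquad\int|\vartheta|^2f\lesssim G .
\end{equation}

\begin{theorem}\label{mod}
For smooth $\varphi$ with $\|\varphi\|_*<\infty$,
\[
\frac{\mathrm d}{\mathrm dt}\ang{\tilde f,\varphi}
=\ang{\tilde f,v_2\partial_1\varphi}+\ang{\Qf,\varphi}
+O(\|\varphi\|_*\,\mathcal E).
\]
\end{theorem}
\begin{proof}
Let $\|\varphi\|_*\le1$. The collisions contribute
\[
\ang{\Qf,\varphi}+\ang{\Qn,\varphi-\chi^\varphi}-\ang{\Qf,\chi^\varphi},
\]
and the last two terms are $O(\mathcal E)$ by Lemmas \ref{EL} and \ref{var}.

Under the shear, $\dot v=v_2e_1$, $\dot z=z_2e_1$ and
$\dot R=\frac\alpha N\int z_2\partial_1k\,f_*$. The derivative of
$z\cdot\nabla^2\varphi(v)z$ is $z\cdot\nabla^2(v_2\partial_1\varphi)z$, which
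completes the first term in the statement. Differentiating $r$ in $\eta$
gives $O(r1_{R\le r\le2R})=O(g)$. It remains to bound
$\pr{\partial_R\Omega^\varphi\,\dot R}$. With
$m_2=\int_{r\le2R}(r/R)^2f_*\lesssim R$, we have
$|\dot R|\lesssim m_2+\int_{r>R}kf_*$. Hence
\[
m_2|\dot R|\lesssim R\int_{r\le2R}(r/R)^4f_*+\int_{r>R}Rkf_*
\lesssim\int gf_* .\qedhere
\]
\end{proof}

\subsection{Two interaction estimates}
Put $\gamma=z_2^2|z_\perp|^2r^{-3}n(r/R)$ and $\Gamma=\pr\gamma$.

\begin{lemma}\label{mor}
If $\alpha$ is small enough, then
$\bar\Gamma+\bar{\mathcal E}\lesssim Y^{1/2}+\bar D+(\bar D\bar U)^{1/2}$.
\end{lemma}
\begin{proof}
Here $C_0$ denotes constants independent of $\alpha$. Let $\omega$ be $g$
with $R(\bar v)$ in place of $R(v)$, so that $\omega$ and $g$ are
comparable. Since $\gamma\ge\hat z_2^4\,r\,n(r/R)$, both
$\omega\hat z_2^2$ and $r^3\omega^2\hat z_2^2$ are at most
$C_0(\omega\gamma)^{1/2}$. Then \eqref{unc} and Young's inequality give
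\begin{equation}\label{gG}
\pr g\le C_0(\Gamma+D).
\end{equation}

We have $|\Omega^0|\le|z_2|$, and $z_2\partial_{z_1}\Omega^0\ge\gamma$
because $n'\ge0$. From
\[
|z_2\partial_1k|\le k\big(\alpha+2r^2/(1+r^2)\big)
\]
and \eqref{R} we get $|\dot R|\le C_0\alpha(R+\int gf_*)$. Moreover
$|\partial_R\Omega^0|\le C_0\min(1,g/R)$. Lemmas \ref{EL} and \ref{var} now
yield
\[
\frac{\mathrm d}{\mathrm dt}\pr{\Omega^0}
\ge\Gamma-C_0\alpha\pr g-C\sqrt{D(G+U)} .
\]
Fix $\alpha$ so that \eqref{gG} absorbs the second term. Integrating in time
and using Young's inequality proves the claim.
\end{proof}

For the second estimate let $q=\ang{z_\perp}$ and
\[
\Lambda=\arsinh\frac{z_1}q-\arsinh\frac{z_1}{(1+t)q}-\frac{z_1}{q^2\ang z},
\qquad\psi=z_2\Lambda .
\]
Then $|\Lambda|\lesssim S$ and $|\nabla^j\Lambda|\lesssim q^{-j}$ for
$j\ge1$. So the derivatives of $\psi$ of order at least two are bounded.
Direct differentiation gives
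\begin{equation}\label{b}
(\partial_t+z_2\partial_{z_1})\psi=b+b_1,\qquad b=\frac{z_2^2r^2}{\ang z^3},
\qquad|b_1|\le\frac{2|z_2|}{1+t}.
\end{equation}
The derivatives of $b_1$ are $O(1/(1+t))$, and $\kappa z_2^2\le b+C\kappa$.

Let $\Psi(t,v,v_*)$ be symmetric, and put
$\varphi_\Psi(v)=\ang{\tilde f,\Psi(v,\cdot)}$ and
$\mathcal T=\partial_t+v_2\partial_{v_1}+v_{*2}\partial_{v_{*1}}$. Theorem
\ref{mod} gives
\begin{equation}\label{two}
\frac{\mathrm d}{\mathrm dt}\ang{\tilde f\otimes\tilde f,\Psi}
=\ang{\tilde f\otimes\tilde f,\mathcal T\Psi}+2\ang{\Qf,\varphi_\Psi}
+O(\|\varphi_\Psi\|_*\mathcal E).
\end{equation}
If $|\nabla^2u|\lesssim\min(r^2,1/r)$ and $|\nabla^4u|\lesssim1$, as is the
case for $u=b$, then
\begin{equation}\label{cmp}
\ang{\tilde f\otimes\tilde f,u}=\pr u+O(G+U).
\end{equation}
This follows from \eqref{th} and
$|\vartheta|\min(r^2,1/r)\lesssim|\vartheta|^2+g+\kappa$. Taking $\Psi=\psi$
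in \eqref{two}, and using \eqref{far}, we obtain
\begin{equation}\label{bony}
\bar B\lesssim SY^{1/2}+\bar U+\bar{\mathcal E}.
\end{equation}

\subsection{A priori bounds}
\begin{theorem}\label{apr}
For large $T$,
\begin{gather*}
Y+\bar U\lesssim S^{4/3},\qquad\bar B\lesssim S^{5/3},\qquad
\bar{\mathcal E}\lesssim S^{7/6},\qquad\bar A\lesssim S^{5/4},\\
\bar D\le S+O(\log S).
\end{gather*}
\end{theorem}
\begin{proof}
For $r\ge1$ we have $\gamma\ge\hat z_2^4$, so
$\pr{\kappa\hat z_2^2}\le(U\Gamma)^{1/2}$. Apply \eqref{unc} with
$\omega=\kappa$, and \eqref{rot} with $i=3$ and $u=\kappa\hat z_3\hat z_2$.
This gives
\begin{equation}\label{UA}
U\lesssim\Gamma+(BD)^{1/2},\qquad A\lesssim(U\Gamma)^{1/2}+(D\Gamma)^{1/2}.
\end{equation}
Theorem \ref{mod} with $\varphi=v_2^2+v_3^2$ gives
$Y\lesssim1+\bar U+\bar{\mathcal E}$. Let $W=\bar U+S$ and $S'=S+\log W$.
By Lemma \ref{mor} and \eqref{budget}, we get in turn
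\[
Y\lesssim W,\qquad\bar D\lesssim S',\qquad
\bar\Gamma+\bar{\mathcal E}\lesssim(S'W)^{1/2}.
\]
Now \eqref{bony} and \eqref{UA} imply $W^2\lesssim S'^2W^{1/2}+S'W$. Hence
$W\lesssim S'^{4/3}$, and so $W\lesssim S^{4/3}$. The other bounds follow by
substitution.
\end{proof}

\section{Long-time behavior}\label{s5}
We now rescale, bound the limiting collision rate from below and from above,
and show that \eqref{budget} makes the two bounds coincide.

\subsection{Rescaled variables}
Let $L=S^{2/3}$. For $1\le t\le T$ put
\[
\sigma=\frac{\log t}S,\qquad x=\frac{v_1}{tL},\qquad y=\frac{v_2}L,\qquad
w=\frac{v_3}L .
\]
Let $\nu_T(\sigma)$ be the law of $(x,y,w)$ under $f(t)$. Its second moments
are bounded. Define
\[
\mu_T(u)=\frac1{L^2}\int_1^T\pr{\kappa u}\dd t,\qquad
\pi_T(u)=\frac1S\int_1^T\pr{\mathfrak d\,u}\dd t .
\]
By Theorem \ref{apr},
\begin{equation}\label{mass}
\mu_T(1)\lesssim1,\qquad\pi_T(1)\le1+o(1),\qquad\mu_T(|y-y_*|^2)\lesssim1/S .
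\end{equation}
Let $\varphi(x,y,w)$ be smooth, with $\|\varphi\|_*<\infty$ and
$\nabla^2((y-x)\partial_x\varphi)$ bounded. Theorem \ref{mod} and
\eqref{far} give, uniformly in $0\le\sigma_1<\sigma_2\le1$,
\begin{equation}\label{one}
\Big[\int\varphi\dd\nu_T\Big]_{\sigma_1}^{\sigma_2}
=S\int_{\sigma_1}^{\sigma_2}\!\!\int(y-x)\partial_x\varphi\dd\nu_T\dd\sigma
+\mu_T(1_{[\sigma_1,\sigma_2]}\Delta_{y,w}\varphi)+o(1).
\end{equation}
Indeed, the errors are
$O(L^{-2}(S+\bar A+\bar{\mathcal E}))$. The choice $\varphi=(x-y)^2$ shows
that
\begin{equation}\label{xy}
\int_0^1\!\!\int(x-y)^2\dd\nu_T\dd\sigma\lesssim1/S .
\end{equation}

Take any sequence $T\to\infty$. Along a subsequence, $\nu_T\dd\sigma$
converges weakly to a measure carried by $\{x=y\}$. We denote its
$(y,w)$-marginal by $\nu(\sigma)\dd\sigma$, and the $y$-marginal of $\nu$ by
$\rho$. We may assume that the $(\sigma,y)$-marginals of $\mu_T$ and $\pi_T$
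converge on the compact set $[0,1]\times[-\infty,\infty]$. Call the limits
$\mu$ and $\pi$, and the densities of their absolutely continuous parts $m$
and $p$.

\subsection{Lower bound for the collision rate}
We first show that few particles lie in dense clusters. Let
$M_1(v)=\int e^{-\ang z}f_*\dd v_*$.

\begin{lemma}\label{dilute}
$\int_0^1\int_{\{M_1>S^2/t\}}f\dd v\dd\sigma\to0$.
\end{lemma}
\begin{proof}
It suffices to consider $\sigma\ge\sigma_1>0$. Theorem \ref{apr} gives
$\int tG\dd\sigma\lesssim S^{1/6}$ and $\int tD\dd\sigma\lesssim1$. So
$G\le t^{-3/4}$ outside a set of $\sigma$ of vanishing measure.

At these times no unit ball has mass above $19/20$. Otherwise, since
$g\gtrsim r^3$ for $r\le2$, a ball of radius $t^{-1/6}$ would have mass at
least $9/10$. Bound the entropy inside this ball by its volume, and outside
by Lemma \ref{gauss}. The result is
$H(f(t))\le(-\frac9{20}+\frac3{10}+o(1))\log t$, contrary to
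$H(f(t))\ge H(f(0))$.

Let $\beta=\beta_0(tM_1/S^2)$, where $\beta_0$ is a smooth cutoff equal to
$0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define
\[
V=\frac\beta{M_1}\int z\,e^{-\ang z}f_*\dd v_*,\qquad
d=\frac{1_{\{tM_1\ge S^2/2\}}}{M_1}\int r\,e^{-\ang z}f_*\dd v_* .
\]
Since $|\nabla\ang z|\le1$, we have $|V|+|\nabla V-\beta I|\lesssim d$.
Jensen's inequality gives $\int d^3f\lesssim tG/S^2$. Integration by parts
on spheres gives
\[
\pr{1_{1\le r\le tS}\,(\Pi:\nabla V-4r^{-2}z\cdot V)}
=-\pr{1_{1\le r\le tS}\,V\cdot\Pi\xi}.
\]
Therefore
\[
\pr{1_{1\le r\le tS}\,\beta}\lesssim(tG/S^2)^{1/3}\big(1+(tSD)^{1/2}\big).
\]
The integral of the right side in $\sigma$ is $O(S^{-1/9})$. At the times
considered above, the left side is at least
$\frac1{20}\int\beta f-O(L^2/S^2)$.
\end{proof}

\begin{lemma}\label{low}
Let $u(\sigma,y,w)\ge0$ be bounded and continuous, and vanish for
$(\sigma,y)$ outside a compact subset of $(0,1)\times\R$. Let $\rho_u$ be
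the $y$-marginal of $u\nu$. Then
\[
\liminf\mu_T(uu_*)\ge\iint2\sigma\rho_u^2\dd y\dd\sigma .
\]
In particular, $\rho$ is a function and $\mu\ge2\sigma\rho^2\dd y\dd\sigma$.
\end{lemma}
\begin{proof}
Replace $u$ by $\tilde u=u\,1_{|w|\le S}1_{M_1\le S^2/t}$. By Lemma
\ref{dilute}, this does not change the limit of $u\nu_T\dd\sigma$. Let
\[
P(z_1)=\int_{S^3}^t2\Big(1-\frac{|z_1|}l\Big)_+\frac{\mathrm dl}{l^2}
\le\min\Big(\frac1{|z_1|},\frac2{S^3}\Big).
\]
Where $\tilde u\tilde u_*\ne0$ we have $|z_\perp|\le S^2$, and hence
$P\le(1+o(1))\kappa+2S^{-3}1_{r<1}$. The last term contributes $O(L^{-2})$
to $L^{-2}\int\pr{P\tilde u\tilde u_*}\dd t$, because $M_1\le S^2/t$.

Let $n_l$ be the $x$-marginal of $\tilde u\nu_T$, averaged over intervals of
length $l/(tL)\le1/L$. Then
\[
\pr{P\tilde u\tilde u_*}=\frac2{tL}\int_{S^3}^t\|n_l\|_2^2\,\frac{\mathrm dl}l .
\]
For any test function $\phi(\sigma,x)$ we have
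$\|n_l\|_2^2\ge2\int\phi n_l-\int\phi^2$. Since $\mathrm dt=tS\dd\sigma$ and
$L^3=S^2$, it follows that
\[
\liminf\mu_T(uu_*)\ge\int2\sigma\Big(2\int\phi\dd\rho_u-\int\phi^2\Big)\dd\sigma .
\]
Take the supremum over $\phi$. For the last assertion let
$u=\zeta(\sigma,y)$, and note that
$\mu_T(\zeta\zeta_*)=\mu_T(\zeta^2)+o(1)$ by \eqref{mass}.
\end{proof}

\subsection{Upper bound for the collision rate}
Let $\zeta(\sigma,y)\ge0$ be smooth and bounded, with bounded derivatives.
Put $B_T(\zeta)=(SL)^{-1}\int_1^T\pr{\zeta\zeta_*\kappa z_2^2}\dd t$. Apply
\eqref{rot} with $i=1$ and $u=\zeta\zeta_*\kappa\hat z_1\hat z_2$. As
$L_1(\zeta\zeta_*)=O(|z_1z_2|/L^2)$, we have
\[
\pr{L_1u}=\pr{\zeta\zeta_*\kappa}+O(A+B/L^2).
\]
The Cauchy--Schwarz inequality and
$\pi_T(\zeta\zeta_*)\le\pi_T(\zeta^2)$ then give
\begin{equation}\label{key}
\mu_T(\zeta^2)^2\le\tfrac12B_T(\zeta)\,\pi_T(\zeta^2)+o(1).
\end{equation}

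\begin{lemma}\label{up}
$m^2\le2\sigma\rho\,m\,p$ almost everywhere.
\end{lemma}
\begin{proof}
\emph{Localization of \eqref{bony}.} Let $\zeta$ have compact support in
$(0,1)\times\R$, and take $\Psi=\zeta\zeta_*\psi$ in \eqref{two}. On its
support $|z_2|\lesssim L$. The second derivatives of $\Psi$ are
$O(S/L)$. Its derivatives of order three to six, and
$\nabla\partial_{v_1}\Psi$, are $O(1)$. Moreover
\[
\Delta_\perp\Psi=L^{-1}\Lambda\,\zeta_*\,\partial_y^2[\zeta\,(y-y_*)]+O(1),
\]
and \eqref{cmp} applies to $\zeta\zeta_*b$. Integrate \eqref{two} in time,
using \eqref{far} and \eqref{b}. The errors total
\[
O\big(S+\bar U+(S/L)(\bar A+\bar{\mathcal E})\big)=O(S^{19/12})=o(SL).
\]
We obtain
\begin{equation}\label{loc}
\begin{split}
B_T(\zeta)\le{}&-2\mu_T(\Xi)
-\int\pr{\partial_\sigma(\zeta\zeta_*)(y-y_*)\Lambda/S}\dd\sigma\\
&+2\int\pr{\zeta\zeta_*|y-y_*|}\dd\sigma+o(1),
\end{split}
\end{equation}
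where, with primes referring to a third particle,
\[
\Xi(t,v)=\int\partial_y^2[\zeta(\sigma,y)(y-y')]\,\zeta(\sigma,y')\,
\frac{\Lambda(t,v-v')}S\,f(v')\dd v' .
\]

For $t\ge1$ we have
$\Lambda=\sgn(z_1)\min(\log t,\log_+(|z_1|/q))+O(1)$. Suppose that $y,y'$
are bounded, $|x'|,|w'|\le S$ and $|x-x'|\ge1/S$. Then, uniformly,
\begin{equation}\label{c}
\frac\Lambda S=c\,\sgn(x-x')+o(1),\qquad
c=\Big(\sigma-\frac1S\log_+\frac{\ang w}{\ang x}\Big)_+\le\sigma .
\end{equation}
Along a further subsequence, the $(\sigma,y,x)$-marginal of $c\mu_T$
converges to a measure $\lambda$, with $x$ ranging over $[-\infty,\infty]$.

\emph{Blow-up.} Let $(\sigma_0,y_0)$ be a point where Lemma \ref{blow}
applies to $\lambda$, and which is a differentiation point of $\rho$, $\mu$
and $\pi$. Write $\rho_0,m_0,p_0$ for the densities there. The constants
associated with $\lambda$ satisfy $m^0\le\sigma_0m_0$.

Pass to the coordinates \eqref{dil}, keeping the same letters. Multiply
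$\nu_T$ by $h^{-1}$, and $\mu_T,\pi_T,B_T$ by $h^{-3}$. Fix $\zeta\not\equiv0$
in the new coordinates. Let $h\to0$, and let $T=T(h)$ grow along the
subsequence so fast that all error terms above vanish and all rescaled
measures have the limits given by Lemma \ref{blow}. In particular,
$\nu_T\dd\sigma\to\rho_0\delta_{x=y}\dd y\dd\sigma$.

We claim that $\nu_T(\sigma)\to\rho_0\delta_{x=y}\dd y$ locally uniformly in
$\sigma$. Let $\phi(y)\ge0$ be a test function. By \eqref{one} and the
convergence of $\mu_T$, the increments of $\int\phi\dd\nu_T$ are at most
$C|\sigma_2-\sigma_1|+o(1)$ in absolute value. For
$\varphi=\phi(y)(x-y)^2/(1+(x-y)^2)$, the transport term in \eqref{one} is
nonpositive, so the forward increments have the same upper bound. Comparison
with averages over short preceding time intervals proves the claim.

The limit has no atoms, so the particles excluded in \eqref{c} have
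vanishing mass. Hence, uniformly,
\[
\Xi=c\,\rho_0\int\partial_y^2[\zeta(\sigma,y)(y-y')]\,\zeta(\sigma,y')
\sgn(x-y')\dd y'+o(1).
\]
We integrate this against $\mu_T$ and pass to the limit. The parts at
$x=\pm\infty$ give zero, being integrals of a $y$-derivative. For the part at
$x=y$ we use
\[
\int\partial_y^2[\zeta(\sigma,y)(y-y')]\sgn(y-y')\dd y=-2\zeta(\sigma,y').
\]
Thus $-2\mu_T(\Xi)\to4\rho_0m^0\iint\zeta^2$. The second term in
\eqref{loc} tends to
\[
-\sigma_0\rho_0^2\iiint\partial_\sigma(\zeta\zeta_*)|y-y_*|=0,
\]
and the third is $O(h^2)$. Consequently
$\limsup B_T(\zeta)\le4\sigma_0\rho_0m_0\iint\zeta^2$. Inserting this in
\eqref{key} gives $m_0^2\le2\sigma_0\rho_0m_0p_0$.
\end{proof}

\subsection{Convergence to the Barenblatt profile}
We are ready for the main theorem.

\begin{theorem}\label{main}
Let $K>0$, and let $f$ be an admissible solution of \eqref{L} with zero mean
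velocity. Let $V(t)$ have density $f(t)$, and put
$\ell(t)=K^{-1/3}(3\log t)^{2/3}$. As $t\to\infty$,
\[
\Big(\frac{V_1}{Kt\,\ell},\ \frac{V_2}\ell,\ \frac{V_3}\ell\Big)
\longrightarrow(X,X,Z)
\]
in law, with convergence of the second moments. Here $X$ has density
$\frac34(1-x^2)_+$, and the law of $(X,Z)$ is determined by \eqref{mom}.
Moreover $H(f(t))=\log t+o(\log t)$.
\end{theorem}
\begin{proof}
We take $K=1$ and continue with the subsequence chosen above.

\emph{First step: equality in the entropy bound.} Lemmas \ref{low} and
\ref{up} give
\[
p\ge\frac m{2\sigma\rho}\ge\rho\qquad\text{a.e. on }\{\rho>0\}.
\]
But $\iint\rho\dd y\dd\sigma=1$, while $\pi$ has mass at most $1$ by
\eqref{mass}. Therefore $\pi=\rho\dd y\dd\sigma$, and $m=2\sigma\rho^2$ on
$\{\rho>0\}$.

Let $E$ be a compact subset of $[0,1]\times[-\infty,\infty]$. Approximate
$1_E$ in \eqref{key} by smooth functions $0\le\zeta\le1$ that are independent
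of $y$ near $y=+\infty$ and near $y=-\infty$. Since $B_T(1)\lesssim1$, we get
$\mu(E)^2\lesssim\pi(E)$. So $\mu$ is absolutely continuous with respect to
$\pi$, and
\begin{equation}\label{mu}
\mu=2\sigma\rho^2\dd y\dd\sigma .
\end{equation}
In particular, $\mu$ has no mass at infinity and none at any single time.

\emph{Second step: the limit equation.} Let $\phi(y,w)$ be bounded and
continuous. Apply Lemma \ref{low} to $u=\zeta(\sigma,y)(1+a\phi)$, for small
$a$ of either sign. By \eqref{mu}, equality holds at $a=0$. Comparing the
terms of first order in $a$, and using \eqref{mass}, we find
\[
\mu_T(\zeta^2\phi)\to\int2\sigma\int\zeta^2\rho\,\phi\dd\nu\dd\sigma .
\]
By \eqref{mu}, we may replace $\zeta^2$ by $1_{[0,\sigma_2]}$. Now
\eqref{one} shows that the $(y,w)$-marginal of $\nu_T(\sigma)$ converges for
every $\sigma$. The limit is a weakly continuous version of $\nu$, and
\[
\partial_\sigma\nu=2\sigma\Delta_{y,w}(\rho\nu),\qquad\nu(0)=\delta_0 .
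\]
With $\tau=\sigma^2$, Lemma \ref{pme} applies. Hence $\nu(1)$ is the law of
$3^{2/3}(X,Z)$.

\emph{Third step: second moments.} Taking $\varphi=y^2$ and $\varphi=w^2$ in
\eqref{one}, we see that both second moments at $\sigma=1$ tend to
\[
2\mu(1)=2\int_0^1\!\!\int\rho_B^2\dd y\dd\tau=\tfrac15\,3^{4/3}.
\]
These are the second moments of $\nu(1)$, since $m_{20}=m_{02}=\frac15$.
Next take $\varphi=(x-y)^2$ and $\sigma_2=1$, and average \eqref{one} over
$\sigma_1\in[1-h,1]$. By \eqref{xy},
\[
\limsup\int(x-y)^2\dd\nu_T(1)\le2\mu(\{\sigma\ge1-h\}).
\]
The right side tends to zero with $h$.

\emph{Conclusion.} The limit does not depend on the subsequence, so the
convergence holds as $T\to\infty$. Finally $\pi_T(1)\to1$, and
\eqref{budget} gives $H(f(T))=S+o(S)$.
\end{proof}

\subsection{Quantification of the heating}
Theorem \ref{main} gives
\[
\Theta_{11}\sim\tfrac15K^2t^2\ell^2,\qquad\Theta_{12}\sim\tfrac15Kt\,\ell^2,
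\qquad\Theta_{22}\sim\Theta_{33}\sim\tfrac15\ell^2 .
\]
Hence $\theta\sim\frac1{15}t^2(3K\log t)^{4/3}$, whatever the initial data.
Without collisions the temperature would grow like $t^2$, with a constant
depending on the data. The usual collision frequency $\theta^{-3/2}$ is
integrable in time, so an estimate based on the scalar temperature would
wrongly suggest that the collisions can be neglected. From \eqref{mom}, the
kurtosis of $X$ is $15/7$ and that of $Z$ is $65/21$. Thus no coordinate of
the limit is Gaussian.

\section{Conclusion}\label{s6}
Under uniform shear, the Landau--Coulomb equation forgets its initial data
and approaches a profile governed by the porous medium equation in the time
$(\log t)^2$. The Gaussian with the full temperature tensor supplies the
sharp entropy bound that selects this profile. The argument is by
compactness and gives no rate of convergence. It also leaves open the
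distribution of $v_2-v_1/(Kt)$ on its own, smaller scale, as well as other
deformation matrices and other soft potentials.

\end{document}
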